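\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Bandlimited Interpolation, the Fair Duel and Multiple Zeros of Power Series with Bounded Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how small a power series with constant term $1$ and coefficients bounded by $1$ can be near the point $1$. Using a form of the Whittaker-Shannon-Kotelnikov (WSK) series that holds for bounded samples, we derive a sampling identity at the points $\sqrt n$, and show that it is the only one whose weights obey these bounds. Our main result is that if such a power series decays like $e^{-\gamma/(1-x)}$, then $\gamma\le\pi^2/4$, with equality only for $\sum(-1)^{\lfloor\sqrt n\rfloor}x^n$. This solves Konyagin's fair duel problem. We then show that the smallest zero of multiplicity $k$ has modulus $1-(\pi^2/8+o(1))/k$, which confirms a prediction of Beaucoup, Borwein, Boyd and Pinner. We also find the sharp constants in the theorems of Borwein, Erd\'elyi and K\'os on zeros in $(0,1]$ and of Borwein and Erd\'elyi on short arcs.
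\end{abstract}

\noindent{\small Mathematics Subject Classification (2020): Primary 30B10; Secondary 30C15, 30D15, 94A20}

\noindent{\small Keywords: Sampling theorem, Paley-Wiener spaces, Fair duel, Littlewood-type problems, Multiple zeros, Theta functions}

\section{Introduction}

Two duellists, each of whom hits with the same small probability $\epsilon$, shoot in an order fixed in advance until one of them is hit. If we record the order as a sequence $q_n=\pm1$ with $q_0=1$, then the difference between their chances of winning is
\[
B_q(\epsilon)=\epsilon\sum_{n=0}^\infty q_n(1-\epsilon)^n.
\]
Konyagin's \textit{fair duel problem} \cite{Gu05} asks for an order, independent of $\epsilon$, that makes this bias as small as possible when $\epsilon\to0$. Simple alternation gives a bias comparable to $\epsilon$, and the Thue-Morse sequence gives roughly $e^{-C\log^2\epsilon}$. G\"unt\"urk \cite{Gu05} obtained a bias of $O(e^{-C/\epsilon})$, and a theorem of Borwein, Erd\'elyi and K\'os \cite{BEK99} shows that only the constant $C$ can be improved. To our knowledge, the best constant and the best order have remained undetermined.

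The natural setting for this question is the class
\[
\B=\Big\{f(z)=\sum_{n=0}^\infty a_nz^n:\ a_0=1,\ a_n\in\mathbb C,\ |a_n|\le1\Big\}.
\]
For any $f$ analytic in the unit disc, we define its \textit{decay exponent} by
\[
\gamma(f)=\liminf_{x\to1^-}\,(1-x)\log\frac1{|f(x)|}.
\]
The fairest duel is the one that maximizes $\gamma$ among the series in $\B$ with coefficients $\pm1$.

Three other extremal problems for $\B$ turn out to depend on the same quantity. The first concerns the least modulus $r(k)$ of a zero of multiplicity $k$. For real coefficients, Beaucoup, Borwein, Boyd and Pinner \cite{BBBP98} proved that
\[
1-\frac{\log(e\sqrt k)}{k+1}\le r(k)\le1-\frac1{k+1}.
\]
From computations with $k\le27$, they predicted that $r(k)$ behaves like $1-C/(k+1)$ for some $C$, probably between $1$ and $4/3$. The second concerns polynomials of degree $n$ in $\B$. It was shown in \cite{BEK99} that these have $O(\sqrt n)$ zeros in $(0,1]$, that this order is attained, and that the multiplicity at $1$ is at most $\frac{16}7\sqrt n+4$. Foster and Krasikov \cite{FK00} lowered the constant $\frac{16}{7}$ to $2\sqrt{\log2}=1.665\ldots$. The third is the theorem of Borwein and Erd\'elyi \cite{BE97} that a polynomial in $\B$ reaches at least $e^{-C/\ell}$ in modulus on every arc of length $\ell$ of the unit circle, where again only $C$ can be improved.

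In this paper, we find all four constants. We show that the maximum of $\gamma$ over $\B$ is $\pi^2/4$, and that it is attained only by
\[
\Theta(z)=\sum_{n=0}^\infty\theta_nz^n,\qquad\theta_n=(-1)^{\lfloor\sqrt n\rfloor}.
\]
In the fairest duel, the two sides therefore alternate in volleys of $1,3,5,7,\ldots$ shots. The decay of $\Theta$ is a classical property of the theta function, and what we contribute is its optimality and uniqueness. The constants in the other three problems are respectively $\pi^2/8=1.2337\ldots$, $\pi/2$ and $\pi^3/4$.

Our approach is to place the coefficient $a_n$ at the point $\sqrt n$. Rapid decay of $f$ then means that the $a_n$ annihilate a space of bandlimited functions. To verify that the $\theta_n$ do so, we use Thakur's extension of the WSK series to bounded data \cite{Th11}, in which a function is divided by a sine-type function and one extra sample makes its expansion converge. In \cite{Th11}, samples with the alternating signs $(-1)^k$ are the bad case that has to be excluded. Here the same signs appear in the extremal series, and the test functions that prove it is extremal can be written as differences of the interpolation kernels.

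Section \ref{SecBG} collects the known results we need. The sampling identity is proved in Section \ref{SecSamp}, the fair duel problem is solved in Section \ref{SecDuel}, and the other three problems are treated in Section \ref{SecZeros}.

\section{Background Material\label{SecBG}}

The notation $A\lesssim B$ stands for $A\le CB$, where $C$ does not depend on the running variables. We use $\hat G(\xi)=\int G(t)e^{-2\pi i\xi t}dt$, and always count zeros with multiplicity. Convergence of power series means locally uniform convergence in the unit disc. For uniformly bounded coefficients this is the same as coefficientwise convergence, so $\B$ is compact.

The \textit{Paley-Wiener space} $PW_b^\infty$ consists of the entire functions of exponential type at most $\pi b$ that are bounded on $\mathbb R$. Equivalently, these are the bounded functions with spectrum in $[-\frac b2,\frac b2]$. Such a function has bounded derivatives of all orders on $\mathbb R$ and satisfies the \textit{Plancherel-Polya inequality} $|G(t)|\le\|G\|_{L^\infty}e^{\pi b|\Im t|}$ \cite{Le96}. The following is the case of integer nodes in \cite[Theorem 1]{Th11}, a variant of a formula of Valiron.

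\begin{thm*}
(Thakur) Let $S(t)=\frac{\sin\pi t}\pi$ and $\tilde x\in\mathbb R\setminus\mathbb Z$. For any $T\in PW_1^\infty$ and $t\in\mathbb C\setminus\mathbb Z$,
\begin{equation}
\frac{T(t)}{S(t)}=\frac{T(\tilde x)}{S(\tilde x)}+\sum_{k=-\infty}^\infty(-1)^kT(k)\left(\frac1{t-k}-\frac1{\tilde x-k}\right).\label{Interp}
\end{equation}
\end{thm*}

We will also use Jacobi's case of the Poisson summation formula. For $\tau>0$ and real $\xi$, it reads
\begin{equation}
\sum_{k=-\infty}^\infty(-1)^ke^{2\pi i\xi k}e^{-\tau k^2}=\sqrt{\frac\pi\tau}\sum_{m=-\infty}^\infty e^{-\pi^2(m+\frac12-\xi)^2/\tau}.\label{Jacobi}
\end{equation}

The next result turns decay along a ray into a uniform estimate. It follows by applying the usual Phragm\'en-Lindel\"of principle \cite{Le96} to $F(v)e^{c'v}$, $c'<c$, first in two quadrants and then in the half plane.

\begin{thm*}
(Phragm\'en-Lindel\"of) Let $F$ be analytic with $|F|\le M$ for $\Re v>\sigma$, and let $c\ge0$. If $\limsup_{v\to+\infty}v^{-1}\log|F(v)|\le-c$, then $|F(v)|\le Me^{-c(\Re v-\sigma)}$ for $\Re v>\sigma$.
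\end{thm*}

Throughout the paper, $z$ and $w$ are related by $w=\frac{1+z}{1-z}$, which maps the unit disc onto $\Re w>0$. In this variable, $\gamma(f)\ge2c$ means that $\limsup_{w\to+\infty}w^{-1}\log|f(z)|\le-c$. If the coefficients of $f$ are bounded by $1$, then
\begin{equation}
|f(z)|\le\frac2{1-|z|^2}=\frac{|w+1|^2}{2\Re w}.\label{Growth}
\end{equation}
Finally, $H^2$ is the Hardy space of the disc, normed by the $l^2$ norm of the coefficients. We write $E_c(z)=e^{-cw}$. This is an inner function, so $\|E_c\|_{H^2}=1$. We refer to \cite{Ga07} for Blaschke products and the inner-outer factorization.

\section{Sampling at the Square Roots of the Integers\label{SecSamp}}

Let $\G$ be the set of even functions $G\in PW_1^\infty$ such that $|G(t)|\lesssim(1+|t|)^{-3}$ on $\mathbb R$. For these functions, $\sum|G(\sqrt n)|<\infty$. We show that $G(0)$ can be recovered from the other samples $G(\sqrt n)$ with weights of modulus at most $1$, and in only one way.

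\begin{thm}\label{ThmSamp}
Every $G\in\G$ satisfies
\begin{equation}
\sum_{n=0}^\infty\theta_nG(\sqrt n)=0.\label{Samp}
\end{equation}
Conversely, if $\sum a_nz^n\in\B$ and $\sum a_nG(\sqrt n)=0$ for all $G\in\G$, then $a_n=\theta_n$ for all $n$.
\end{thm}

\begin{proof}
Replacing $G(t)$ by $G(bt)$ and letting $b\to1^-$ with dominated convergence, we see that it is enough to prove (\ref{Samp}) when $G$ has type at most $\pi b<\pi$. The Plancherel-Polya inequality for $G$ and $t^3G$ gives $|G(t)|\lesssim(1+|t|)^{-3}e^{\pi b|\Im t|}$ on $\mathbb C$. Define
\[
T(t)=\sum_{j=0}^\infty G\big(\sqrt{t^2+j}\big).
\]
Each term is entire because $G$ is even. The quantity $2(\Im\sqrt\zeta)^2=|\zeta|-\Re\zeta$ does not increase when $j\ge0$ is added to $\zeta$. Hence the series converges locally uniformly, and
\[
|T(t)|\lesssim e^{\pi b|\Im t|}\sum_{j=0}^\infty(1+|t^2+j|)^{-3/2}\lesssim e^{\pi b|\Im t|}.
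\]
So $T$ is an even function in $PW_b^\infty$, with the bounded samples $T(k)=\sum_{n\ge k^2}G(\sqrt n)$.

Since $T/S$ is odd, we can take the odd part of (\ref{Interp}) in $t$. This eliminates the extra sample and leaves
\[
\frac{T(t)}{S(t)}=\sum_{k=-\infty}^\infty(-1)^kT(k)\frac t{t^2-k^2}.
\]
We multiply by $t$, set $t=iy$ with $y>0$, and rearrange the absolutely convergent double sum to get
\[
\frac{\pi y\,T(iy)}{\sinh\pi y}=\sum_{n=0}^\infty G(\sqrt n)\sum_{|k|\le\sqrt n}\frac{(-1)^ky^2}{y^2+k^2}.
\]
As $y\to\infty$, the left side tends to $0$ because $b<1$. The inner sum has the form $1-2d_1+2d_2-\cdots$ with $1\ge d_1\ge d_2\ge\cdots\ge0$, so it lies in $[-1,1]$, and it tends to $\theta_n$. Dominated convergence gives (\ref{Samp}).

For the converse, we use the functions
\[
G_k(t)=S(t)\left(\frac1t-\frac1{2(t-k)}-\frac1{2(t+k)}\right)=\frac{k^2\sin\pi t}{\pi t(k^2-t^2)},\qquad k\ge1.
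\]
They belong to $\G$, satisfy $G_k(0)=1$ and $G_k(\pm k)=\frac12(-1)^{k+1}$, and vanish at all other integers. If $n$ is not a square, then $\sin(\pi\sqrt n)$ has the sign $\theta_n$. Together with $G_1(1)=\frac12$, this shows that
\[
G_1(\sqrt n)=-\theta_n|G_1(\sqrt n)|,\qquad n\ge1,
\]
and that $G_1(\sqrt n)=0$ only for $n=4,9,16,\ldots$. Subtracting (\ref{Samp}) from the hypothesis gives
\[
0=\sum_{n=1}^\infty(a_n-\theta_n)G_1(\sqrt n)=\sum_{n=1}^\infty(1-\theta_na_n)|G_1(\sqrt n)|.
\]
Since $|a_n|\le1$, the real part of $1-\theta_na_n$ is positive unless $a_n=\theta_n$. Thus $a_n=\theta_n$, except possibly at $n=k^2$ with $k\ge2$. The same subtraction for $G_k$ now reduces to $(a_{k^2}-\theta_{k^2})G_k(k)=0$, which settles the remaining coefficients.
\end{proof}

The use of a test function whose signs match the extremal sequence goes back to Markov's work on $L^1$ approximation. What is special here is that the sign changes of $\sin(\pi\sqrt n)$ fall exactly on integers $n$, so the discrete problem has an explicit solution.

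\begin{example*}
The series $\Theta(z)=1-z-z^2-z^3+z^4+\cdots+z^8-z^9-\cdots$ satisfies $\gamma(\Theta)=\pi^2/4$.
\end{example*}

Indeed, $(1-z)\Theta(z)=\sum_{k\in\mathbb Z}(-1)^kz^{k^2}$. We apply (\ref{Jacobi}) with $\xi=0$ and $e^{-\tau}=1-\epsilon$, so that $\frac1\tau=\frac1\epsilon-\frac12+O(\epsilon)$. This gives
\begin{equation}
B_\theta(\epsilon)\sim2e^{\pi^2/8}\sqrt{\frac\pi\epsilon}\,e^{-\pi^2/(4\epsilon)},\qquad\epsilon\to0.\label{Bias}
\end{equation}

\section{The Fairest Duel\label{SecDuel}}

Our main theorem says that this example cannot be improved.

\begin{thm}\label{ThmDuel}
Every $f\in\B$ satisfies $\gamma(f)\le\pi^2/4$, with equality if and only if $f=\Theta$. Moreover, there is an absolute constant $\delta>0$ such that $\gamma(f)\le\pi^2/4-\delta$ for every $f\in\B\setminus\{\Theta\}$ with coefficients $\pm1$.
\end{thm}

In terms of the duel, every other order $q$ has $|B_q(\epsilon)|\ge e^{\delta/(2\epsilon)}B_\theta(\epsilon)$ for arbitrarily small values of $\epsilon$. The theorem also shows that nothing is gained by allowing fractional or complex coefficients.

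The proof rests on two lemmas. The first shows that rapid decay is preserved under limits, and the second converts it into the hypothesis of Theorem \ref{ThmSamp}.

\begin{lem}\label{LemUSC}
The function $\gamma$ is upper semicontinuous on $\B$.
\end{lem}

\begin{proof}
By (\ref{Growth}), $\gamma\ge0$ on $\B$ and $|f(z)/(w+1)^2|\le\frac12$ for $\Re w>1$. For $c\ge0$, the Phragm\'en-Lindel\"of theorem then shows that $\gamma(f)\ge2c$ if and only if $|f(z)|\le\frac12(w+1)^2e^{-c(w-1)}$ for all real $w>1$. This is a closed condition on $f$.
\end{proof}

\begin{lem}\label{LemAnn}
If $f=\sum a_nz^n\in\B$ and $\gamma(f)\ge\pi^2/4$, then $\sum a_nG(\sqrt n)=0$ for all $G\in\G$.
\end{lem}

\begin{proof}
For $\Re v>1$, we have
\begin{equation}
\sum_{n=0}^\infty|e^{-n/v}|\le1+\frac{|v|^2}{\Re v}\le2|v|^2.\label{Geom}
\end{equation}
Since $1-e^{-1/v}\sim1/v$ as $v\to+\infty$, the Phragm\'en-Lindel\"of theorem applied to $v^{-2}f(e^{-1/v})$ gives
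\begin{equation}
|f(e^{-1/v})|\le2|v|^2e^{-\frac{\pi^2}4(\Re v-1)}.\label{Decay}
\end{equation}

Assume first that $G$ is an even Schwartz function with spectrum in $[-\eta,\eta]$, $\eta<\frac12$. A smooth even function is a smooth function of $\xi^2$ \cite{Wh43}. We can therefore write $\hat G(\xi)=\Psi(\pi^2\xi^2)$, where $\Psi\in C^\infty(\mathbb R)$ is supported in $[-1,\pi^2\eta^2]$. Let $L(v)=\int\Psi(s)e^{sv}ds$. Integration by parts gives $|L(v)|\lesssim|v|^{-4}e^{\pi^2\eta^2\Re v}$ for $\Re v>0$. By Fourier inversion, for every $\sigma\ge2$,
\[
\hat G(\xi)=\frac1{2\pi i}\int_{\Re v=\sigma}L(v)e^{-\pi^2\xi^2v}dv.
\]
The inverse Fourier transform of $e^{-\pi^2\xi^2v}$ is $(\pi v)^{-1/2}e^{-t^2/v}$. We evaluate at $t=\sqrt n$ and sum, using (\ref{Geom}) to interchange the sum and the integral:
\[
\sum_{n=0}^\infty a_nG(\sqrt n)=\frac1{2\pi i}\int_{\Re v=\sigma}\frac{L(v)}{\sqrt{\pi v}}f(e^{-1/v})dv.
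\]
By (\ref{Decay}), the right side is $O(e^{\pi^2(\eta^2-1/4)\sigma})$. Letting $\sigma\to\infty$ shows that it vanishes.

For general $G\in\G$, fix an even Schwartz function $\beta$ with $\beta(0)=1$ and spectrum in $[-\frac14,\frac14]$. For $\frac12<b<1$, the function $G(bt)\beta((1-b)t)$ is of the kind just treated, with $\eta=\frac{1+b}4$. It is $O((1+|t|)^{-3})$ uniformly in $b$, so we can let $b\to1^-$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDuel}]
If $\gamma(f)\ge\pi^2/4$, then Lemma \ref{LemAnn} and Theorem \ref{ThmSamp} give $f=\Theta$. Together with (\ref{Bias}), this proves the first statement.

Let $\mathcal K$ be the set of series $g=\sum g_nz^n\in\B$ with $g_n\in\{-1,0,1\}$ and $(g_1,g_4)\ne(-1,1)$. It is compact and does not contain $\Theta$. By Lemma \ref{LemUSC}, $\gamma$ attains a maximum $\pi^2/4-\delta$ on $\mathcal K$, with $\delta>0$. Now suppose that $f\in\B\setminus\{\Theta\}$ has coefficients $\pm1$. Let $N\ge1$ be the first index where $f$ and $\Theta$ differ, and put
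\[
g(z)=\frac{\theta_N}{2z^N}\big(\Theta(z)-f(z)\big).
\]
Then $g_0=1$ and $g_n\in\{0,\theta_N\theta_{N+n}\}$. If $(g_1,g_4)=(-1,1)$, then $\theta_n$ changes sign twice between $N$ and $N+4$, so $[N+1,N+4]$ contains two squares. This is impossible for $N\ge1$. Hence $g\in\mathcal K$, and
\[
\gamma(f)=\min(\gamma(f),\gamma(\Theta))\le\gamma(g)\le\frac{\pi^2}4-\delta.\qedhere
\]
\end{proof}

\section{Multiple Zeros and Short Arcs\label{SecZeros}}

We turn to the other three problems. In each of them, a factor of the series converges to $E_c$, and the threshold will be $c=\pi^2/8$. The series $\Theta$ cannot be used directly for constructions, since its coefficients leave no room for error. We first show that any loss in the exponent creates such room.

\begin{lem}\label{LemBuild}
Let $0<c<\pi^2/8$. There is a real polynomial $U$ with the following property. If $\|\Phi_j\|_{H^2}\le1$ and $\Phi_j\to E_c$, then $U\Phi_j/(U(0)\Phi_j(0))\in\B$ for all large $j$.
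\end{lem}

\begin{proof}
Define $\eta\in(0,\frac12)$ by $\pi^2(\frac12-\eta)^2=2c$. Take a real, even Schwartz function $\beta\not\equiv0$ with spectrum in $[-\frac\eta2,\frac\eta2]$, and let $\phi(t)=\int_t^\infty s\beta(s)^2ds$. Then $\phi$ is an even Schwartz function with spectrum in $[-\eta,\eta]$, and it is positive and strictly decreasing on $[0,\infty)$. Consider
\[
F(z)=\sum_{n=0}^\infty\theta_n\,\phi\big(\lfloor\sqrt n\rfloor+\tfrac12\big)z^n.
\]
Its coefficients are summable, so $F$ is bounded. Its constant term exceeds the modulus of every other coefficient by at least $2d:=\phi(\frac12)-\phi(\frac32)>0$. Since $\phi$ is even,
\[
(1-z)F(z)=\sum_{k\in\mathbb Z}(-1)^k\phi\big(k+\tfrac12\big)z^{k^2}=\int_{-\eta}^\eta\hat\phi(\xi)e^{\pi i\xi}\sum_{k\in\mathbb Z}(-1)^ke^{2\pi i\xi k}z^{k^2}d\xi.
\]
By (\ref{Jacobi}), this is $O(\tau^{-1/2}e^{-2c/\tau})$ for $z=e^{-\tau}$ and $\tau\to0^+$. Hence $\gamma(F)\ge2c$, and the Phragm\'en-Lindel\"of theorem in $\Re w>0$ shows that $F/E_c$ is bounded.

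Let $U$ be a Taylor polynomial of $F/E_c$ with $\|U-F/E_c\|_{H^2}<d$, so that $\|UE_c-F\|_{H^2}<d$. The $\Phi_j$ converge weakly to $E_c$ in $H^2$, and $\|\Phi_j\|_{H^2}\le\|E_c\|_{H^2}$, so they converge in norm. For large $j$ we thus have $\|U\Phi_j-F\|_{H^2}<d$, and the constant term of $U\Phi_j$ is larger in modulus than all its other coefficients.
\end{proof}

The next lemma goes in the opposite direction. The use of interior discs and lenses to offset the growth in (\ref{Growth}) comes from \cite{BE97,BEK99}. Here we apply the resulting estimates along the whole radius and pass to a limit, which avoids any loss in the constant.

\begin{lem}\label{LemLimit}
Let $f_j$ be power series with coefficients bounded by $1$, suppose that $f_j\to f\not\equiv0$, and let $c>0$. Then $\gamma(f)\ge2c$ in each of the following cases.

(a) $f_j$ has at least $k_j$ zeros in $(0,1-c/k_j]$, where $k_j\to\infty$.

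(b) $f_j$ is a polynomial of degree at most $n_j$ with at least $m_j$ zeros in $(0,1]$, where $n_j\to\infty$ and $m_j^2/n_j\to2c$.

(c) $f_j$ is a polynomial with $|f_j(e^{it})|\le e^{-2\pi c/\ell_j}$ for $|t|\le\ell_j/2$, where $\ell_j\to0$.
\end{lem}

\begin{proof}
Fix $x\in(0,1)$ and let $w_0=\frac{1+x}{1-x}$. By Hurwitz's theorem, the number of zeros of $f_j$ in $[0,x]$ is at most some $C_x$ for all large $j$. We omit the subscript from $k_j$, $m_j$, $n_j$ and $\ell_j$, and write $P(w)=f_j(z)/(w+1)^2$.

(a) By (\ref{Growth}), $|P|\le\frac12$ for $\Re w>1$. At least $k-C_x$ zeros $w'$ of $P$ satisfy $w_0<w'\le1+2k/c$. The Blaschke factor of such a zero in this half plane has modulus
\[
\frac{w'-w_0}{w'+w_0-2}\le\exp\left(-2\,\frac{w_0-1}{w'-1}\right)\le e^{-c(w_0-1)/k}
\]
at $w_0$. Letting $j\to\infty$, we obtain $|f(x)|\le\frac12(w_0+1)^2e^{-c(w_0-1)}$. As $x$ was arbitrary, $\gamma(f)\ge2c$.

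(b) Fix $0<\epsilon<1$ and let $R=(1+\epsilon)n/m$, which tends to infinity. The rational function $P$ has no pole on the sphere except at $w=-1$, where the order is at most $n+2$. By (\ref{Growth}), $|P|\le\frac1{2\epsilon}$ on the segment $\epsilon+i[-R,R]$. The map
\[
w=\epsilon+\frac R2\left(\frac1\zeta-\zeta\right)
\]
sends $|\zeta|<1$ conformally onto the complement of this segment in the sphere. The points $w_0$ and $-1$ correspond to $\zeta=e^{-s}$ and $\zeta=-e^{-u}$, where $R\sinh s=w_0-\epsilon$ and $R\sinh u=1+\epsilon$. The zeros of $f_j$ in $(x,1]$ correspond to points of $[0,e^{-s})$, and each of their Blaschke factors has modulus at most $e^{-s}$ at $\zeta=e^{-s}$. At the same point, the reciprocal of the Blaschke factor of the pole is
\[
\frac{1+e^{-s-u}}{e^{-s}+e^{-u}}=\frac{\cosh\frac{s+u}2}{\cosh\frac{s-u}2}\le e^{su/2},
\]
because $\log\cosh t-t^2/2$ decreases in $|t|$. The maximum principle now gives
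\[
|P(w_0)|\le\frac1{2\epsilon}\exp\left(\frac{(n+2)su}2-(m-C_x)s\right).
\]
As $j\to\infty$, we have $u\sim m/n$ and $s\sim(w_0-\epsilon)/R$, so the exponent tends to $-c(w_0-\epsilon)/(1+\epsilon)$. Therefore $\gamma(f)\ge2c/(1+\epsilon)$, and we let $\epsilon\to0$.

(c) Let $R=\cot(\ell/4)$, so that the arc corresponds to $\{w=iy:|y|\ge R\}$. The function $\alpha(w)=\Re\arctan(w/R)$ is bounded and harmonic for $\Re w>0$, and equals $\pi/2$ on the interior of the arc. It satisfies $\sin2\alpha(w)=2R\Re w/|R^2+w^2|$. Its level curve $\alpha(w)=\alpha(1)$ is a circular arc joining $-iR$ to $iR$, on which $|R^2+w^2|=(R^2+1)\Re w$. By (\ref{Growth}), the function
\[
Q(w)=\frac{R^2+w^2}{R^2+1}P(w)
\]
satisfies $|Q|\le\frac12$ on this curve. It is a polynomial in $z$, and $|Q|\le|f_j|\le e^{-2\pi c/\ell}$ on the original arc. The maximum principle in the region between the two arcs gives
\[
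\log|Q(w_0)|\le-\frac{2\pi c}\ell\cdot\frac{\alpha(w_0)-\alpha(1)}{\pi/2-\alpha(1)}.
\]
Since $R\sim4/\ell$, the right side tends to $-c(w_0-1)$. Thus $|f(x)|\le(w_0+1)^2e^{-c(w_0-1)}$, and $\gamma(f)\ge2c$.
\end{proof}

\begin{thm}\label{ThmZeros}
The following statements hold, both for $\B$ and for its subclass of series with real coefficients.

I: The infimum $r(k)$ of the moduli of zeros of multiplicity at least $k$ satisfies
\[
r(k)=1-\frac{\pi^2/8+o(1)}k,\qquad k\to\infty.
\]

II: Among polynomials of degree at most $n$, the largest multiplicity of a zero at $1$ and the largest number of zeros in $(0,1]$ are both $(\frac\pi2+o(1))\sqrt n$ as $n\to\infty$.

III: With the infimum taken over polynomials of all degrees,
\[
\inf_f\max_{|t|\le\ell/2}|f(e^{it})|=\exp\left(-\frac{\pi^3/4+o(1)}\ell\right),\qquad\ell\to0.
\]
\end{thm}

\begin{proof}
Since $\B$ is compact, Lemma \ref{LemLimit} and Theorem \ref{ThmDuel} show that no sequence in $\B$ satisfies (a), (b) or (c) with $c>\pi^2/8$. The class $\B$ is also invariant under rotations of $z$, so a multiple zero can be assumed to be positive. This proves the lower bounds in (I) and (III) and the upper bounds in (II). For the reverse inequalities, we fix $0<c<\pi^2/8$, apply Lemma \ref{LemBuild} to suitable functions with real coefficients, and let $c\to\pi^2/8$ at the end.

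For (I), let $r=1-c/k$ and $W=\frac{1+r}{1-r}\sim2k/c$. The inner functions
\[
\Phi_k(z)=\left(\frac{r-z}{1-rz}\right)^k=\left(\frac{W-w}{W+w}\right)^k
\]
converge to $E_c$. Lemma \ref{LemBuild} gives $r(k)\le1-c/k$ for all large $k$.

For (II), let $m=\lfloor\sqrt{2cn}\rfloor$, and let $V$ be the space of real polynomials of degree at most $n$ that are divisible by $(1-z)^m$. Let $\Phi_n$ be the orthogonal projection of the constant $1$ onto $V$, rescaled so that $\|\Phi_n\|_{H^2}=1$. The coefficient vectors of $V$ form the orthogonal complement of $p_0,\ldots,p_{m-1}$ in $l^2(\{0,\ldots,n\})$, where the $p_i$ are the orthonormal discrete Chebyshev polynomials. The formulas in \cite[Section 2.8]{Sz75} give
\[
p_i(0)^2=\frac{(2i+1)\,n!^2}{(n-i)!\,(n+i+1)!}=A_i-A_{i+1},\qquad A_i=\frac{n!^2}{(n-i)!\,(n+i)!}.
\]
Hence $\Phi_n(0)>0$ and
\[
\Phi_n(0)^2=1-\sum_{i<m}p_i(0)^2=A_m=\prod_{i<m}\frac{n-i}{n+i+1}\to e^{-2c}.
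\]
We claim that $\Phi_n\to E_c$. Any subsequential limit $\Phi$ has $\|\Phi\|_{H^2}\le1$ and $\Phi(0)=e^{-c}$, and Lemma \ref{LemLimit}(b) gives $\gamma(\Phi)\ge2c$. Write $\Phi=IO$, with $I$ inner and $O$ outer. As $\log|O|$ is the Poisson integral of an integrable function, $(1-x)\log|O(x)|\to0$ as $x\to1^-$. Thus $\gamma(I)\ge2c$, and $|I|\le|E_c|$ by the Phragm\'en-Lindel\"of theorem. It follows that
\[
e^{-c}=|I(0)||O(0)|\le e^{-c}\|O\|_{H^2}\le e^{-c}.
\]
Equality forces $O$ and $I/E_c$ to be constant, so $\Phi=E_c$, as claimed. For large $n$, Lemma \ref{LemBuild} now yields a real polynomial in $\B$ of degree at most $n+\deg U$ that is divisible by $(1-z)^m$. This proves (II), since $U$ does not depend on $n$ and $\sqrt{2c}\to\pi/2$.

For (III), let $R=\cot\frac{\ell+\ell^2}4$ and $\Phi_\ell(z)=\exp(-cR\arctan(w/R))$. Then $|\Phi_\ell|\le1$, and $\Phi_\ell\to E_c$ as $\ell\to0$. On the open arc $|t|<(\ell+\ell^2)/2$, the function $\Phi_\ell(e^{it})$ is continuous and has modulus $e^{-\pi cR/2}$. For small $\ell$, Lemma \ref{LemBuild} therefore gives a bounded $f\in\B$ with real coefficients that is continuous on this arc and satisfies
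\[
|f(e^{it})|\le\exp\left(-\frac{2\pi c+o(1)}\ell\right)
\]
there. The Fej\'er means of $f$ are real polynomials in $\B$, and they converge to $f$ uniformly for $|t|\le\ell/2$. Since $2\pi c\to\pi^3/4$, this proves (III).
\end{proof}

\begin{rem*}
By the Hahn-Banach theorem, some polynomial in $\B$ of degree at most $n$ is divisible by $(1-z)^m$ if and only if $|p(0)|\le\sum_{i=1}^n|p(i)|$ for all polynomials $p$ of degree less than $m$. Theorem \ref{ThmZeros}(II) thus also shows that the least degree of a polynomial with $|p(0)|>\sum_{i=1}^n|p(i)|$, the quantity estimated in \cite{BEK99,FK00}, is $(\frac\pi2+o(1))\sqrt n$.
\end{rem*}

\begin{rem*}
The restrictions on zeros and on small values in Theorem \ref{ThmZeros} apply in particular to coefficients in $\{-1,0,1\}$, but we do not claim that they are sharp for that class. In contrast, Theorem \ref{ThmDuel} is sharp for every set of coefficients that contains $\pm1$ and lies in the closed unit disc.
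\end{rem*}

\end{document}
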